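\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.7cm,right=2.7cm,top=2.8cm,bottom=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dive}{\operatorname{div}}

\title[A converse to Pohozaev's theorem]{A converse to Pohozaev's theorem for local and nonlocal critical problems in domains of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

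\begin{abstract}
In a smooth bounded domain of $\R^N$, $N\geq5$, which is invariant under the rotations of four variables, the Dirichlet problem for $-\Delta u=|u|^{4/(N-2)}u$ has a nontrivial solution if and only if the domain is not conformally star-shaped. The existence part gives infinitely many sign-changing solutions, and it holds for the fractional Laplacian as well.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $\Omega\subset\R^N$ be a smooth, bounded, connected open set, let $0<s\leq1$ and $N>2s$, and consider
\begin{equation}\label{prob}
\begin{cases}
(-\Delta)^su=|u|^{\frac{4s}{N-2s}}u&\text{in $\Omega$},\\
u=0&\text{in $\R^N\setminus\Omega$}.
\end{cases}
\end{equation}
Solutions are weak solutions in $X_\Omega=\{u\in\dot H^s(\R^N):u=0\text{ outside }\Omega\}$, with norm $[u]_s=\|(-\Delta)^{s/2}u\|_{L^2}$. For $s=1$ this is the usual Dirichlet problem. The basic question about \eqref{prob} is which domains carry a nontrivial solution. The main answers in the literature are these.

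\vskip2pt\noindent
$\bullet$ A star-shaped domain carries no nontrivial solution if $s=1$ \cite{Poh}, and no positive one if $s<1$ \cite{FW,RS}.

\vskip2pt\noindent
$\bullet$ For $s=1$, nontrivial $\mathbb Z_2$-homology gives a positive solution \cite{Cor,BC}. Brezis \cite{Bre} asked whether noncontractibility suffices. For $s<1$ and domains with a small hole, see \cite{SSS}.

\vskip2pt\noindent
$\bullet$ Some contractible domains carry positive solutions. This is due to Dancer, Ding and Passaseo \cite{Dan,Ding,Pas} for $s=1$, and to Mosconi, Shioji and Squassina \cite{MSS} for $s<1$. Their domains arise by removing a thin set from a noncontractible one. For sign-changing solutions see \cite{CW}.

\vskip2pt\noindent
$\bullet$ There are infinitely many solutions if $\Omega$ has a symmetry group all of whose orbits in $\overline\Omega$ are infinite, since compactness is then restored; see \cite{CF}. This argument breaks down when the group has fixed points.

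\vskip2pt
Pohozaev's argument works for every conformal Killing field
\[
X(\xi)=a+A\xi+c\,\xi+2(b\cdot\xi)\xi-|\xi|^2b,\qquad a,b\in\R^N,\quad c\in\R,\quad A^T=-A;
\]
see Reichel \cite{Rei} for a systematic account. With $\nu$ the outer normal, we call $\Omega$ {\em conformally star-shaped} if one such field satisfies
\begin{equation}\label{star}
X\cdot\nu\geq0\quad\text{and}\quad X\cdot\nu\not\equiv0\qquad\text{on $\partial\Omega$}.
\end{equation}
A wide gap separates \eqref{star} from the sufficient conditions listed above. For positive solutions one cannot expect to close it, because nonexistence persists in nearly star-shaped domains \cite{Dan2}; see also \cite{CCL}.

\subsection{Main result}
We show that the gap closes completely, in a large class of domains, once solutions may change sign. Write $\xi=(z,y)\in\R^4\times\R^{N-4}$ and assume that
\begin{equation}\label{sym}
(z,y)\in\Omega,\quad |z'|=|z|\qquad\Longrightarrow\qquad(z',y)\in\Omega.
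\end{equation}
Every solid of revolution about the $\xi_N$-axis satisfies \eqref{sym}. The cross-section of $\Omega$ is arbitrary, and $\Omega$ may meet the fixed set $\{z=0\}$.

\begin{theorem}\label{main}
Let $N\geq5$ and $0<s\leq1$, and let $\Omega$ satisfy \eqref{sym}. If $\Omega$ is not conformally star-shaped, then \eqref{prob} has a sequence of sign-changing solutions $u_j$ with $[u_j]_s\to\infty$.
\end{theorem}

\begin{theorem}\label{iff}
Let $N\geq5$ and $s=1$, and let $\Omega$ satisfy \eqref{sym}. The following are equivalent:
\begin{enumerate}
\item problem \eqref{prob} has a nontrivial solution;
\item problem \eqref{prob} has infinitely many solutions;
\item $\Omega$ is not conformally star-shaped.
\end{enumerate}
\end{theorem}

Solvability is thus decided by a linear inequality in finitely many unknowns. No topological or smallness hypothesis enters. Here are two special cases.

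\begin{corollary}\label{cor}
Let $N\geq5$ and $0<s\leq 1$, and let $\Omega$ satisfy \eqref{sym}. Then \eqref{prob} has infinitely many solutions if either
\begin{enumerate}
\item $\Omega$ is not contractible, or
\item $\Omega$ lies in a shell $\{R_1<|\xi|<R_2\}$, $R_1>0$, and contains the part of the shell where $|\xi_N|<\eps|\xi|$, for some $\eps>0$.
\end{enumerate}
\end{corollary}

The first case includes acyclic domains, to which \cite{BC} does not apply. The second concerns the model domain of \cite{MSS}, a shell with a thin tunnel: for sign-changing solutions the tunnel may be widened until barely more than half of the shell is left.

We do not know whether \eqref{sym} can be dropped, and the method does not reach $N=3,4$. For $s<1$ we claim no converse to Theorem \ref{main}. As observed in \cite{MSS}, the classical proof of the converse would require unique continuation from the boundary.

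Let us outline the proof. The orbit space of $\Omega\setminus\{z=0\}$ is a domain $D$ in the hyperbolic space of dimension $N-3$, whose isometries preserve the equation. We work with functions that oscillate very fast on the spheres $|z|={\rm const}$. Those of almost least energy concentrate on a Clifford torus and behave like particles in $D$. Particles of the same sign attract, particles of opposite signs repel, and $\partial D$ repels all of them. Only the nearest neighbours matter. A row of particles is therefore a bar, under tension if the signs agree and under compression if they alternate. From such bars we build a rigid, self-stressed body which follows any prescribed path in $D$. If \eqref{star} fails, the path can be chosen so that the body is stuck: every small isometry, other than a symmetry of $D$, pushes some part of it towards $\partial D$. A body which is stuck has an equilibrium position, and this gives the solution.

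The main difficulty is that we have no uniqueness or nondegeneracy result for a single particle, so we cannot use a Lyapunov--Schmidt reduction. We use only the direction of each force and the logarithm of its size, which follow from positivity, and we conclude by Wa\.zewski's retraction argument.

Several ingredients have antecedents. Sign characters combined with the Hopf action were used by Clapp \cite{Cla}, and in \cite{HS} for fractional problems. Balanced networks go back to Kapouleas \cite{Kap}, and Ao, Musso, Pacard and Wei \cite{AMPW} built planar networks of positive and negative bumps for the subcritical Schr\"odinger equation. Gluing without nondegeneracy originates with S\'er\'e \cite{Ser}. The projective invariance of self-stresses is classical; see \cite{Izm}.

\subsection{Plan of the paper}
Section \ref{prelim} sets up the symmetric class and its potential theory. In Section \ref{config}, which is finite dimensional, we construct the body. Section \ref{estimates} contains the estimates for the forces, and Section \ref{existence} the topological argument and the proofs of the results above.

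\section{Preliminaries}\label{prelim}

From now on $N\geq5$, \eqref{sym} holds, and
\[
q=\frac{2N}{N-2s},\qquad p=q-1,\qquad q'=\frac qp,\qquad n=N-3 .
\]

\subsection{Symmetric functions}
Write $z=r\theta$ with $\theta\in\Sp^3$, and regard $x=(y,r)$ as a point of the half-space model $\HH$ of $n$-dimensional hyperbolic space, with distance $d$ and balls $B(x,\rho)$. Then $\{z\neq0\}$ is conformal to $M=\HH\times\Sp^3$, and
\begin{equation}\label{chord}
|\xi-\xi'|^2=2rr'\big(\cosh d(x,x')-\theta\cdot\theta'\big).
\end{equation}
We identify $u\in\dot H^s(\R^N)$ with the function $r^{N/q}u$ on $M$, and a right-hand side $f$ with $r^{N/q'}f$. This preserves the $L^q$ norm of $u$, the $L^{q'}$ norm of $f$ and the pairing $\langle f,u\rangle$. Unless we say otherwise, integrals and Lebesgue norms $|\cdot|_t$ refer to $M$. Sets, functions and vector fields on $\HH$ are tacitly lifted to $M$.

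We have $\Omega\setminus\{z=0\}=D\times\Sp^3$ with $D\subset\HH$ smooth and connected. Put $\delta(x)=\dist(x,\HH\setminus D)$. Let $G$ be the identity component of the isometry group of $\HH$, and $\g$ its Lie algebra of Killing fields. The group $G$ acts on $\R^N\cup\{\infty\}$ by M\"obius maps, so it preserves $[\cdot]_s$. If $\Omega$ is not conformally star-shaped, then
\begin{equation}\label{H}
X\in\g,\ \ X\cdot\nu\geq0\text{ on }\partial D\qquad\Longrightarrow\qquad X\in\kk:=\{Y\in\g:Y\cdot\nu=0\text{ on }\partial D\}.
\end{equation}

Write $\theta=(e^{i\phi_1}\cos\alpha,e^{i\phi_2}\sin\alpha)\in\mathbb C^2$ with $\alpha\in[0,\pi/2]$, and let $\phi=\phi_1-\phi_2$. Let $L$ be a large integer and $\Lambda=2L$. Constants $c,C$ never depend on $L$. A function is {\em symmetric} if it depends only on $(x,\alpha,\phi)$ and is odd and $2\pi/L$-periodic in $\phi$. The projection $\Pi$ onto symmetric functions is a signed average over a compact subgroup of $O(4)$, and it annihilates all polynomials in $\theta$ of degree less than $\Lambda$.

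Let $E$ be the symmetric part of $\dot H^s(\R^N)$, let $E_\Omega=E\cap X_\Omega$, and set
\[
S_L=\inf_{u\in E\setminus\{0\}}\frac{[u]_s^2}{|u|_q^2},\qquad\|u\|^2=(u,u)=\frac{[u]_s^2}{S_L},\qquad I(u)=\frac12\|u\|^2-\frac1q|u|_q^q .
\]
Thus $|u|_q\leq\|u\|$ on $E$. If $u\neq0$ is critical for $I$ on $E_\Omega$, then $S_L^{1/(q-2)}u$ is a sign-changing solution of \eqref{prob}. The Sobolev inequality, and a test function of the form $\chi(x)\,{\rm Im}(\theta_1\bar\theta_2)^L$, give
\[
c\leq S_L\leq C\Lambda^2 .
\]
In particular $\|v\|\leq C\|v\|_{C^1(M)}$ if $v$ is supported over a unit ball of $\HH$.

On symmetric functions in $\R^N$ we have $-\Delta\geq\Lambda^2|z|^{-2}$. The L\"owner--Heinz inequality gives $(-\Delta)^s\geq\Lambda^{2s}|z|^{-2s}$, that is,
\begin{equation}\label{hardy}
|u|_2\leq\Lambda^{-s}[u]_s\qquad\text{for $u\in E$}.
\end{equation}
Symmetric functions are invariant under the free action $\theta\mapsto e^{it}\theta$, so locally they depend on $N-1$ variables. Hence, with $q_1=2(N-1)/(N-1-2s)>q$ and $A\subset\HH$ compact,
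\begin{equation}\label{sub}
|u|_{L^{q_1}(A)}\leq C_A[u]_s,\qquad\text{and $E\to L^q(A)$ is compact}.
\end{equation}

We also recall a regularity result. Let $u\in X_\Omega$ solve $(-\Delta)^su=W|u|^{p-1}u$ in $\Omega$, with $W\in C^\infty(\overline\Omega)$. Then $u$ is bounded \cite[Theorem 3.2]{IMS}, and by \cite[Theorem 1.4]{RS} it is continuous in $\R^N$ and $C^1$ in $\Omega$, with $|\nabla u|$ at most a constant times $\dist(\cdot,\partial\Omega)^{s-1}$. For $s=1$ this is classical. So, as a function on $\R^N$,
\begin{equation}\label{reg}
u\in C^1(\Omega)\cap L^\infty(\R^N)\cap W^{1,1}(\R^N).
\end{equation}

\subsection{Order and balayage}
For symmetric $u$ write $u\succeq0$ if $u\sin L\phi\geq0$. Let $u^\pm=\pm u\,\one_{\{\pm u\sin L\phi>0\}}$, so that $u=u^+-u^-$ and $u^\pm\succeq0$. For $F\in E^*$ write $F\succeq0$ if $\langle F,v\rangle\geq0$ for all $v\succeq0$. Let $\Gamma:E^*\to E$ be the Riesz isometry, $(\Gamma F,v)=\langle F,v\rangle$, and let $P$ be the orthogonal projection of $E$ onto $E_\Omega$. For a symmetric $g\in L^{q'}$ vanishing outside $\Omega$, define $\mu[g]\in E^*$ by
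\[
\Gamma\mu[g]=(1-P)\Gamma g .
\]
Then $\mu[g]$ vanishes on $E_\Omega$, $\Gamma\mu[g]=\Gamma g$ outside $\Omega$, and $\langle\mu[g],\Gamma g\rangle=\|\mu[g]\|_*^2$.

\begin{lemma}\label{order}
If $u\in E$, then $u^\pm\in E$ and $(u^+,u^-)\leq0$. The maps $\Gamma$ and $\mu[\cdot]$ preserve $\succeq$. If $g\succeq0$ and $\psi,\tilde\psi\in C_c^\infty(\HH;[0,1])$ with $\tilde\psi=1$ on $\supp\psi$, then
\begin{equation}\label{bal}
\|\psi\mu[g]\|_*\leq\min\big\{|g|_{q'},\ \|\tilde\psi\,\Gamma g\|\big\}.
\end{equation}
\end{lemma}

\begin{proof}
The heat flow in $\R^N$ preserves symmetry, and continuous symmetric functions vanish on the boundary of $\{{\rm Im}(z_1\bar z_2)^L>0\}$. By the maximum principle in this set, $e^{t\Delta}$ preserves $\succeq$. So in $L^2(\R^N)$ the form $Q_t(u)=\langle u,u-e^{t\Delta}u\rangle$ satisfies $Q_t(u)\geq Q_t(u^+)+Q_t(u^-)$. Now $[u]_s^2=c\int_0^\infty t^{-1-s}Q_t(u)\,dt$ for $s<1$, and $[u]_1^2=\lim_{t\to0}Q_t(u)/t$. We get $\|u^+\|^2+\|u^-\|^2\leq\|u\|^2$, first in $L^2(\R^N)$ and then by density. This is the first assertion.

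If $F\succeq0$ and $v=\Gamma F$, then $0\leq(v,v^-)\leq-\|v^-\|^2$, so $v\succeq0$. For $g\succeq0$ let $v_t\in E$ solve $\Gamma^{-1}v_t+t\one_{\HH\setminus D}v_t=g$. The same argument gives $v_t\succeq0$, and $v_t\rightharpoonup P\Gamma g$ as $t\to\infty$. Hence $\mu=\mu[g]$ is the weak limit of $t\one_{\HH\setminus D}v_t$, and $\mu\succeq0$. Moreover $\Gamma(\psi\mu)\preceq\Gamma\mu\preceq\Gamma g$, so that
\[
\|\psi\mu\|_*^2\leq\langle\psi\mu,\Gamma g\rangle=\langle\psi\mu,\tilde\psi\,\Gamma g\rangle,
\]
which gives \eqref{bal}.
\end{proof}

\subsection{The kernel}
By \eqref{chord}, $\Gamma$ is the integral operator on $M$ with kernel
\[
\K(d,\theta,\theta')=c\,S_L\,\Pi\big[(\cosh d-\theta\cdot\theta')^{-N/q}\big],\qquad d=d(x,x').
\]
Put $\K'=-\partial_d\K$. A sequence $g=g_L\succeq0$ is {\em charged} at $x\in\HH$ if for each $\eps>0$ and all large $L$
\[
\int_{A_\eps(x)}|g|\geq e^{-\eps\Lambda},\qquad A_\eps(x)=\big\{d(\cdot,x)<\eps,\ |\alpha-\tfrac\pi4|<\eps,\ |\sin L\phi|>e^{-\eps\Lambda}\big\}.
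\]

\begin{lemma}\label{kernel}
The kernel has the following properties.
\begin{enumerate}
\item For $0<h\leq1$ and $d\geq h$, $\K$ and its derivatives of order at most two are bounded by $(\Lambda/h)^Ce^{-\Lambda d}$.
\item Where $\sin L\phi\,\sin L\phi'\geq0$ we have $\K\geq0$ and $\K'(d)\geq c\,(\K(d)-\K(d+1))\geq0$, with $c>0$ locally uniform in $d>0$.
\item If $g,g'$ are charged at $x\neq x'$, then $\langle g,\Gamma g'\rangle\geq e^{-(d(x,x')+o(1))\Lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $(2\cosh d-2t)^{-N/q}=\sum_{j\geq0}C_j(t)e^{-(j+N/q)d}$, where $C_j$ is a Gegenbauer polynomial of degree $j$. On $[-1,1]$, $C_j$ and its first two derivatives grow at most polynomially in $j$. The projection $\Pi$ removes the terms with $j<\Lambda$, and we sum the others.

(2) We have $\K=cS_L\int_0^\infty t^{N/q-1}e^{-t\cosh d}P_t\,dt$ with $P_t=\Pi[e^{t\theta\cdot\theta'}]$. Up to a positive factor, $P_t$ is a value of the projected heat kernel. So it has the sign of $\sin L\phi\sin L\phi'$, by the proof of Lemma \ref{order}. Now use $1-e^{-tb}\leq tb$ with $b=\cosh(d+1)-\cosh d$.

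(3) Expanding $e^{t\theta\cdot\theta'}$ in modified Bessel functions gives
\[
P_t=2\sum_{j\geq1}I_{jL}(t\cos\alpha\cos\alpha')\,I_{jL}(t\sin\alpha\sin\alpha')\sin jL\phi\,\sin jL\phi' .
\]
The terms with $j\geq2$ involve only degrees at least $2\Lambda$. As in (1), they contribute $O(\Lambda^Ce^{-2\Lambda d})$ to $\K$. For $j=1$ we use Debye's formula \cite[\S10.41]{DLMF}: locally uniformly in $b>0$,
\[
L^{-1}\log I_L(Lb)\to\sqrt{1+b^2}-\operatorname{arsinh}(1/b).
\]
For $b=1/\sinh d$ the limit is $\coth d-d$. Keep only the part of the integral where $0\leq t-\Lambda/\sinh d\leq1$. For small $\eps$ and large $L$ we find $|\K|\geq e^{-(d(x,x')+C\eps)\Lambda}$ on $A_\eps(x)\times A_\eps(x')$. Since $\K gg'\geq0$ everywhere, (3) follows.
\end{proof}

\subsection{Concentration}
Let $\widehat\HH=\HH\times[0,\pi/2]$ be the space of the variables $(x,\alpha)$, with balls $\widehat B$. For $u\in E$ let $\omega^\pm$ be the image in $\widehat\HH$ of the measure $|u^\pm|^q$. We fix
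\[
\eta=\Lambda^{-1/2},\qquad\tau=\Lambda^{-s/4}.
\]

\begin{lemma}\label{conc}
Let $u\in E$. If $\zeta_j$ are functions on $\widehat\HH$ with $\sum\zeta_j^2=1$ and $\sum|\nabla\zeta_j|^2\leq C\eta^{-2}$, then
\begin{equation}\label{ims}
\sum_j\big|\,\|\zeta_ju\|^2-(u,\zeta_j^2u)\big|\leq C\tau^4\|u\|^2 .
\end{equation}
Moreover
\begin{equation}\label{cc}
(1+C\tau^4)\|u\|^2\geq\sum_\pm\int\omega^\pm\big(\widehat B(a,\eta)\big)^{\frac2q-1}\,d\omega^\pm(a).
\end{equation}
Finally, there is $w\succeq0$ in $E$, supported in a ball of radius $2\eta$, with $|w|_q=1$ and $\|w\|^2\leq1+C\tau^4$.
\end{lemma}

\begin{proof}
For $s<1$, in Euclidean terms, $S_L$ times the left side of \eqref{ims} is at most
\[
C\iint\sum_j\frac{(\zeta_j(\xi)-\zeta_j(\xi'))^2}{|\xi-\xi'|^{N+2s}}\,u(\xi)^2\,d\xi\,d\xi'
\leq C\iint\min\Big\{1,\frac{|\xi-\xi'|^2}{\eta^2|z|^2}\Big\}\frac{u(\xi)^2\,d\xi\,d\xi'}{|\xi-\xi'|^{N+2s}} .
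\]
This equals $C\eta^{-2s}\int u^2|z|^{-2s}d\xi$. The same bound is immediate for $s=1$. By \eqref{hardy} we get \eqref{ims}, since $(\eta\Lambda)^{-2s}=\tau^4$.

Next choose the $\zeta_j$ with supports of diameter less than $\eta$. By H\"older's inequality,
\[
\|\zeta_ju^\pm\|^2\geq|\zeta_ju^\pm|_q^2\geq\omega^\pm(\supp\zeta_j)^{\frac2q-1}\int\zeta_j^2\,d\omega^\pm .
\]
Summing, and using \eqref{ims} and Lemma \ref{order}, we obtain \eqref{cc}. If $|u|_q=1$ and $\|u\|^2\leq1+\tau^4$, then \eqref{cc} gives a sign and a ball with $\omega^\pm(\widehat B(a,\eta))\geq1-C\tau^4$. Cut $u^\pm$ off outside this ball and normalize it. By \eqref{ims} the result is the required $w$.
\end{proof}

The next lemma says that concentration occurs on a Clifford torus.

\begin{lemma}\label{clifford}
Suppose that, along a sequence $L\to\infty$, the supports of $v_L\in E$ shrink to a point $(x,\alpha)\in\widehat\HH$ and $\|v_L\|/|v_L|_q\to1$. Then $\alpha=\pi/4$.
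\end{lemma}

\begin{proof}
Otherwise we may assume that $x=(0,1)$ and $\alpha<\pi/4$. We work in $\R^N$ with $r_i=|z_i|$. For symmetric functions the volume element is a multiple of $r_1r_2\,dy\,dr_1dr_2\,d\phi$, and
\[
|\nabla v|^2=|\nabla_{y,r_1,r_2}v|^2+(r_1^{-2}+r_2^{-2})v_\phi^2 .
\]
Let $\Psi$ fix $\phi_1,\phi_2$ and act on $(y,r_1,r_2)$ as a homothety of ratio $\kappa>1$, chosen as follows. If $\alpha>0$, then $\kappa=1/\sin2\alpha$ and $\Psi$ sends $(0,\cos\alpha,\sin\alpha)$ to $(0,1/\sqrt2,1/\sqrt2)$. If $\alpha=0$, then $\kappa=2$ and $\Psi$ fixes $(0,1,0)$. In both cases, near the given point, $\Psi$ multiplies volumes by $\kappa^{N-1}$ and $|\nabla v|^2$ by $\kappa^{-2}$, up to a factor as close to $1$ as we wish.

Let $Tv=(\zeta v)\circ\Psi^{-1}$, where $\zeta$ is a fixed cutoff with small support, equal to $1$ near the point. Given $\eps>0$, for large $L$ the squared norm of $T$ is at most $(1+\eps)\kappa^{N-1}$ on symmetric $L^2(\R^N)$. On symmetric $\dot H^1$ it is at most $(1+\eps)\kappa^{N-3}$, since \eqref{hardy} with $s=1$ controls the term with $\nabla\zeta$. By interpolation $[Tv_L]_s^2\leq(1+\eps)\kappa^{N-1-2s}[v_L]_s^2$, while $|Tv_L|_q^q\geq(1-\eps)\kappa^{N-1}|v_L|_q^q$. So $T$ multiplies the Sobolev quotient of $v_L$ by at most $(1+C\eps)\kappa^{-2s/N}<1$. This contradicts the definition of $S_L$.
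\end{proof}

\section{Trapped configurations}\label{config}

Consider distinct points $x_1,\dots,x_k\in D$, called {\em atoms}, with signs $\sigma_i=\pm1$. A {\em motion} consists of a partition of the atoms into {\em clusters} and of fields $X_i\in\g$ which agree within each cluster. The atom $x_i$ moves with velocity $X_i(x_i)$, and a dot denotes the corresponding derivative. The {\em range} $\ell$ of the motion is the least of the numbers $2\delta(x_i)$ and of the distances between atoms of different clusters. The motion is {\em descending} if
\begin{align}
\sigma_i\sigma_j\,\dot d(x_i,x_j)<0&\quad\text{whenever $x_i,x_j$ are in different clusters and $d(x_i,x_j)=\ell$},\label{D1}\\
\dot d(x_i,b)>0&\quad\text{whenever $b\in\partial D$ is a fixed point with $2d(x_i,b)=\ell$}.\label{D2}
\end{align}
For a given partition this is an open condition.

A {\em block} is a product $B^{\rm in}\times B^{\rm out}$ of closed Euclidean balls, possibly of dimension zero, together with a continuous vector field which points strictly inward on $\partial B^{\rm in}\times B^{\rm out}$ and strictly outward on $B^{\rm in}\times\partial B^{\rm out}$.

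\begin{proposition}\label{trap}
Assume \eqref{H}. There are signs $\sigma_1,\dots,\sigma_k$, not all equal, a closed ball $Q_0\subset\kk$, blocks $(Q_j,v_j)$ for $1\leq j\leq J$, and a local diffeomorphism $\Theta$ from a neighbourhood of $Q=Q_0\times\dots\times Q_J$ into the space of $k$-tuples of distinct points of $D$, with these properties.
\begin{enumerate}
\item A variation of $t_0\in Q_0$ moves all the atoms by a common field in $\kk$.
\item For $j\geq1$ and $t\in Q$, the vector $d\Theta(v_j)$ is the velocity of a motion whose clusters do not depend on $t$ and whose fields are continuous in $t$. This motion is descending whenever $t_j\in\partial Q_j$.
\end{enumerate}
\end{proposition}

\subsection{Folds}
Finitely many smooth positive functions $\ell_e$ on a manifold have a {\em fold} at a point $o$ if, at $o$:
\begin{enumerate}
\item[(F1)] up to a factor there is exactly one relation $\sum t_e\,d\ell_e=0$, and all $t_e\neq0$;
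\item[(F2)] $\sum t_e\ell_e\neq0$;
\item[(F3)] the Hessian of $\sum t_e\ell_e$ is nondegenerate on $\bigcap\ker d\ell_e$.
\end{enumerate}
These conditions persist under small perturbations for which the differentials remain dependent. In our applications the $\ell_e$ are lengths of bars and the $t_e$ form a self-stress.

\begin{lemma}\label{fold}
Let $o$ be a fold, and put $d_e=\ell_e/\ell_e(o)$ and $\epsilon_e=\operatorname{sign}t_e$.
\begin{enumerate}
\item Arbitrarily near $o$ there are folds at which all the ratios $\ell_e/\ell_{e'}$ are rational.
\item In suitable coordinates there are arbitrarily small blocks $(Q,v)$ centred at $o$ such that, at every point of $\partial Q$, we have $\epsilon_e\,v\cdot\nabla d_e>0$ for each $e$ which minimizes $d_e$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize the weights $w_e=|t_e|\ell_e(o)$ to have sum $1$, and let $\langle a,b\rangle=\sum w_ea_eb_e$. Let $\pi$ be the orthogonal projection onto $\one^\perp$, where $\one=(1,\dots,1)$. Put $\mathbf d=(d_e)$, $c=\pi\mathbf d$ and $F=\langle\epsilon,\mathbf d\rangle$. By (F1) the differential of $\mathbf d$ at $o$ has range $\epsilon^\perp$, and by (F2) $S=\langle\epsilon,\one\rangle\neq0$. So $c$ is a submersion at $o$, with kernel $\bigcap\ker d\ell_e$. By (F3) and the Morse lemma with parameters, there are coordinates $(c,y)$ in which
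\[
F=F(o)+\mathfrak q(y)+\psi(c),\qquad\mathfrak q(y)=|y'|^2-|y''|^2,\qquad\psi(c)=O(|c|^2).
\]
Note that $\mathbf d=c+S^{-1}(F-\langle\epsilon,c\rangle)\one$. On $\{y=0\}$ the $y$-derivatives of $\mathbf d$ vanish, so these points are folds. The map $c\mapsto[\mathbf d(c,0)]$ is a local diffeomorphism into projective space. This proves (1).

For (2), let $\kappa=|\nabla\mathfrak q|^2=4|y|^2$ and define $v$ by
\[
\dot c=\pi\big(\epsilon(\kappa\one-c)\big),\qquad\dot y=\nabla\mathfrak q(y),
\]
with componentwise products. Then $\dot{\mathbf d}=\epsilon(\kappa\one-c)+\gamma\one$ for a scalar $\gamma$. Pairing with $\epsilon$ gives $\dot F=\kappa+\gamma S$. Also $\dot F=\kappa+\nabla\psi\cdot\dot c$. Therefore
\[
\epsilon_e\dot d_e=4|y|^2-c_e+O\big(|c|(|c|+|y|^2)\big).
\]
If $d_e$ is minimal then $c_e\leq-|c|/C$, so this is positive near $o$, except at $o$. The linear part of $v$ is self-adjoint. It is invertible, because $\pi(\epsilon c)=0$ forces $c\in\R\epsilon$, and then $c=0$ as $S\neq0$. So the product of balls of the same small radius in its contracting and expanding subspaces is a block.
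\end{proof}

\begin{lemma}\label{subdiv}
Let $\ell_e=d(a_e,b_e)$, where $a_e,b_e\in\HH$ depend smoothly on the point of the manifold. Suppose that the $\ell_e$ have a fold at which $\ell_e=m_eh$ with integers $m_e$. Insert $m_e-1$ freely movable points in each segment $[a_e,b_e]$. Then the lengths of all the pieces have a fold at the evenly spaced position, and each piece of the segment $e$ has coefficient $t_e$.
\end{lemma}

\begin{proof}
Describe each new point by its position along the moving geodesic through $a_e,b_e$ and by its normal displacement. To first order the lengths do not depend on the normal displacements. The longitudinal variables force a relation to have equal coefficients along each segment. This gives (F1) and (F2). The common kernel is the sum of the old kernel and the space of normal displacements. The sum of the pieces of $e$ is $\ell_e$, plus a positive definite quadratic form in its normal displacements, plus terms of higher order. So the Hessian is block diagonal with nondegenerate blocks.
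\end{proof}

\subsection{Hubs}
Inscribe a regular simplex in the unit sphere of a tangent space of $\HH$. Its vertices are at angular distance $\vartheta=\arccos(-1/n)\in(90^\circ,120^\circ]$. Divide each of the arcs joining them into $m\geq2$ equal parts. We obtain a graph with vertices $p_i$. A {\em hub} of size $\varrho$ has the inner joints $\exp(\varrho p_i)$ and the outer joints $\exp(2\varrho p_i)$. Its bars are geodesic segments. Each edge of the graph gives an {\em inner bar} and an {\em outer bar}, and each $p_i$ gives a {\em spoke} joining the corresponding inner and outer joints.

We fix $m$ large. For small $\varrho$, bars meet only at joints, at angles greater than $80^\circ$, and the outer bars are within $1^\circ$ of being perpendicular to the adjacent spokes. The joints do not lie in a hyperplane, so $G$ acts freely on their positions.

\begin{lemma}\label{hub}
For small $\varrho$, the lengths of the bars, as functions of the positions of the joints modulo $G$, have a fold at the hub, with $t_e<0$ exactly on the outer bars.
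\end{lemma}

\begin{proof}
The inner and outer bars have lengths $A(\varrho)$ and $A(2\varrho)$, where $\sinh(A(r)/2)=\sinh r\,\sin(\vartheta/2m)$. The function $A$ is increasing and strictly convex. By symmetry, equilibrium at a joint needs to be checked only in the radial direction, and it holds for
\[
t_e=-\frac1{A'(2\varrho)}\ \text{ (outer bars)},\qquad t_e=\frac1{A'(\varrho)}\ \text{ (inner bars)},\qquad t_e=\frac{\deg p_i}2\ \text{ (spoke at $p_i$)}.
\]
At each joint the directions of the bars satisfy only one linear relation, so (F1) follows by connectedness. Next, $\sum t_e\ell_e$ is the number of edges of the graph times
\[
\varrho+\frac{A(\varrho)}{A'(\varrho)}-\frac{A(2\varrho)}{A'(2\varrho)}=\int_\varrho^{2\varrho}\frac{AA''}{A'^2}\,dr>0,
\]
which is (F2).

After rescaling, the lengths converge smoothly to Euclidean lengths as $\varrho\to0$, and (F1) holds in the limit too. It is therefore enough to prove (F3) for the Euclidean hub with joints $p_i$ and $2p_i$. Let $A_0=2\sin(\vartheta/2m)$ and $w_i=A_0^2\deg(p_i)/2$, so that
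\begin{equation}\label{eig}
\textstyle\sum_{j\sim i}(p_i-p_j)=w_ip_i .
\end{equation}
Displace the inner joints by $u_i$ and the outer ones by $u_i+v_i$. The common kernel is defined by the conditions that $u_i-u_j$ and $v_i-v_j$ are orthogonal to $p_i-p_j$ for $i\sim j$, and that $v_i\perp p_i$. Let $\mathcal E(u)=\sum_{\rm edges}|u_i-u_j|^2$. On the kernel, the Hessian is $-A_0^{-2}$ times
\[
\tfrac12\mathcal E(u+v)-\mathcal E(u)-\sum w_i|v_i|^2=-\tfrac12\mathcal E(u-v)+\Big(\mathcal E(v)-\sum w_i|v_i|^2\Big).
\]
The variables $u-v$ and $v$ are independent, and the first term is negative definite modulo translations.

By \eqref{eig}, infinitesimal rotations lie in the null space of the second term. The field $v$ preserves to first order the spherical length of each arc, hence the mutual angles of the vertices of the simplex. After subtracting a rotation we may therefore assume that $v$ vanishes at those vertices. Along each arc the second term is then at least
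\[
\Big(4\sin^2\frac\pi{2m}-4\sin^2\frac\vartheta{2m}\Big)\sum|v_i|^2 .
\]
As $\vartheta<\pi$, this term is positive definite modulo rotations. So the null space of the Hessian consists of the rigid motions.
\end{proof}

We shall use the hyperboloid model $\HH\subset\R^{n+1}$. There a self-stress on joints $a_i$ is a solution of $\sum_j(t_{ij}/\sinh\ell_{ij})\,a_i\wedge a_j=0$ for all $i$. Its existence is preserved by invertible linear maps and by rescaling the vectors $a_i$. Hence the image of a hub under a projective map close to the identity is still a fold.

\subsection{Proof of Proposition \ref{trap}}
\

\vskip2pt\noindent
{\em Step 1: the cage.} Let $\mathfrak m$ be a complement of $\kk$ in $\g$, with a Euclidean norm. By \eqref{H} and compactness there are $c>0$ and finitely many points $b_j\in\partial D$ such that $\max_jY\cdot\nu(b_j)\geq4c|Y|$ for all $Y\in\mathfrak m$. Let $b_j'$ be the point at depth $\delta_0$ on the inner normal at $b_j$. For small $\delta_0$, the $b_j'$ lie in a compact connected set $Z\subset\{\delta\geq\delta_0\}$, contained in a ball independent of $\delta_0$. We may assume that, in the concentric ball of twice the radius, $\delta$ is smooth and nearest boundary points are unique on $\{0<\delta<3\delta_0\}$. We may also assume that $\min_jY\cdot\nabla\delta(b_j')\leq-3c|Y|$.

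Fix $R\ll\delta_0$ and then $\gamma\ll R$. Let the atoms lie within $\gamma$ of $Z$, with an atom within $\gamma$ of each $b_j'$. For $Y\in\mathfrak m$ with $|Y|\leq R$, the atoms $\exp(Y)x_i$ lie in $\{\delta>\delta_0/2\}$. For $|Y|=R$ put $h_i(t)=\delta(\exp(tY)x_i)$. Then $\min_ih_i(1)\leq\delta_0-2cR$, whereas $h_i(0)\geq\delta_0-cR$ for all $i$. If $i$ minimizes $h_i(1)$, it follows that
\[
h_i'(1)\leq h_i(1)-h_i(0)+CR^2\leq-cR+CR^2<0 .
\]
So the motion with a single cluster and field $-Y$ is descending at $(\exp(Y)x_i)_i$.

\vskip2pt\noindent
{\em Step 2: a chain of hubs.} Take a smooth embedded arc through all the $b_j'$, within $\gamma/4$ of $Z$. Mark points on it at a small spacing, and displace every second one by the same amount along a continuous unit normal field. This gives a simple geodesic polygon, within $\gamma/2$ of $Z$, which has a vertex within $\gamma/2$ of each $b_j'$ and whose angles are within $1^\circ$ of $90^\circ$.

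Put a very small hub $H_j$ at each vertex. Since $90^\circ<\vartheta\leq120^\circ$, we can turn it so that the sides of the polygon leave within $16^\circ$ of distinct vertices of its simplex. We join $H_j$ to $H_{j+1}$ by a {\em link} of $\dim G+1$ bars $[P_e,P_e']$. Here $P_e$ lies on one of the $n$ outer bars of $H_j$ at the vertex which faces $H_{j+1}$, and $P_e'$ is placed likewise on $H_{j+1}$. The link bars then meet these outer bars at angles between $70^\circ$ and $110^\circ$.

We claim that, after small perturbations, the following hold:
\begin{enumerate}
\item[(a)] each hub is a fold, and the lengths of its bars have rational ratios;
\item[(b)] for each link, the functions $g\mapsto d(P_e,gP_e')$ on $G$ have a fold at the identity;
\item[(c)] the link bars are pairwise disjoint, and they meet the hubs only at their endpoints, which are not joints.
\end{enumerate}
The differential of $d(P_e,gP_e')$ is represented by $P_e\wedge P_e'/\sinh d(P_e,P_e')\in\bigwedge^2\R^{n+1}\cong\g^*$. So (F1) says that any $\dim G$ of these bivectors form a basis, and then (F3) is vacuous.

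If $n=2$, take four disjoint generic segments between one outer bar of $H_j$ and one of $H_{j+1}$. No three of their lines are projectively concurrent, which is (F1). Also (c) holds, because the hubs are convex and the two links at a hub diverge.

If $n\geq3$, let $p_0\in\R^{n+1}$ be the facing vertex of $H_j$, and choose $p_1,\dots,p_n$ on the $n$ outer bars at $p_0$. These vectors form a basis. Define $p_0',\dots,p_n'$ on $H_{j+1}$ in the same way, and write $p'=\mathsf Mp$ with a matrix $\mathsf M$. We use the bars $[p_i,p_l']$ for $i<l$, and the bar $[p_n,p_0']$. Condition (F1) is the nonvanishing of finitely many polynomials in $\mathsf M$. Let us exhibit one $\mathsf M$ for which it holds.

The bivectors $p_i\wedge p_l'$, $i<l$, form a basis provided that $p_0,\dots,p_{l-1},p_l',\dots,p_n'$ are independent for each $l\geq1$. Indeed, a skew form which annihilates them then has $p_n',p_{n-1}',\dots,p_1'$ in its kernel, one after the other, and so it is zero. Moreover $\sum\mathsf T_{il}\,p_i\wedge p_l'=0$ if and only if $\mathsf{TM}$ is symmetric. Let $\mathsf S$ be an invertible symmetric tridiagonal matrix with ones next to the diagonal. Let $\mathsf T_0$ have ones in the places $(i,i+1)$ and $(n,0)$, and zeros elsewhere. For $\mathsf M=\mathsf T_0^{-1}\mathsf S$ we have $p_l'\in p_l+{\rm span}(p_0,\dots,p_{l-1})$ for $l\geq1$, so the independence condition holds. It still holds for $\mathsf M=\mathsf T^{-1}\mathsf S$, where $\mathsf T$ is close to $\mathsf T_0$ and is nonzero exactly in the places of our bars. This $\mathsf M$ satisfies (F1).

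Thus (F1) holds for generic $\mathsf M$. We achieve it by applying to each hub a generic projective map close to the identity. This also makes the outer bars of consecutive hubs pairwise skew.

For every $n$, Lemma \ref{fold}(1) now gives (a) without spoiling these open conditions. We then slide the endpoints of the link bars slightly along the outer bars. For $n\geq3$ this gives (c), because a generic transversal to two skew lines misses any given third line. For (F2), fix all the bars of a link but one. Let $\varphi$ be the linear functional such that
\[
\varphi(P\wedge P')=d(P,P')\sinh d(P,P')
\]
for each of them. Then (F2) fails exactly when the last bar satisfies this equation too. Move its endpoint $P$ along the geodesic which carries it, with arclength $t$. Both sides are analytic in $t\in\R$. As $t\to\infty$ the left side is $O(e^t)$, and the right side grows like $te^t$. So they agree only at isolated values of $t$, and the claim is proved.

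\vskip2pt\noindent
{\em Step 3: atoms.} Let $h>0$ be small. By (a) we can divide the bars of each hub into even numbers of pieces of one common length, which depends on the hub and lies in $[h,1.05h]$. The joints and the division points are atoms. Move each endpoint of a link bar to a nearest atom; (b) and (c) persist.

By (F1) and (F2), for each link the map $(g,\kappa)\mapsto(\kappa^{-1}d(P_e,gP_e'))_e$ is a local diffeomorphism at $({\rm id},1)$, uniformly in $h$. Move $H_{j+1}$, and all that follows it, by an isometry at distance $O(h)$ from the identity. In this way we make the lengths in the link even multiples of $1.15\kappa h$, with $\kappa=1+O(h)$. We divide the link bars accordingly, with a spacing in $[1.1h,1.2h]$.

Give the sign $+$ to all the joints and to all the atoms on bars with $t_e<0$, which include the outer bars. Let the signs alternate along the bars with $t_e>0$. This is consistent, because the numbers of pieces are even. Consecutive atoms on a bar $e$ then satisfy $\sigma_i\sigma_j=-\epsilon_e$.

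Let two bars meet at an angle $\beta\geq70^\circ$, and let $h_1\leq h_2\leq1.2h_1$ be their spacings. Take an atom on each, other than the common one. By comparison with the Euclidean law of cosines, their squared distance is at least $2(1-\cos\beta)h_1h_2>h_2^2$. Disjoint bars stay at a distance independent of $h$. So for small $h$, {\em two atoms which are not consecutive on a bar are farther apart than the spacing of any bar containing either of them}. We also take $1.2h<\delta_0$.

\vskip2pt\noindent
{\em Step 4: blocks.} Near this configuration, write the atoms of $H_j$ as $g_j\mathsf s_j$, where $g_j\in G$ and $\mathsf s_j$ lies in a slice transverse to the $G$-orbit. We use the following coordinates:
\begin{itemize}
\item $g_1=\exp(t_0)\exp(Y)$, with $t_0$ in a small ball $Q_0\subset\kk$ and $Y\in\mathfrak m$;
\item for each link, $g_j^{-1}g_{j+1}$ and the images under $g_j^{-1}$ of its interior atoms;
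\item for each hub, $\mathsf s_j$.
\end{itemize}
They define $\Theta$, and (1) holds because $\kk$ is a subalgebra. Note that $\exp(t_0)$ preserves $D$. For $Y$ we take the block $B^{\rm in}=\{|Y|\leq R\}$ with the field $-Y$. For each link and each hub we take a small block given by Lemmas \ref{subdiv} and \ref{fold}(2).

The field of a link generates a motion whose clusters are its individual interior atoms, everything before the link, and everything after it. The field of a hub generates a motion whose clusters are its individual atoms and the set of all other atoms. By Step 3, in both cases the range is attained only at pieces of that link or hub. So Lemma \ref{fold}(2) gives \eqref{D1} on the boundary of the block, and \eqref{D2} is vacuous. For a link this is first obtained with undeformed hubs. By openness and compactness it remains true if the blocks of the hubs are then chosen small enough. Finally, if all these blocks are small, Step 1 applies to the block of $Y$. \qed

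\section{Estimates}\label{estimates}

In this section $x_1,\dots,x_k\in D$ are fixed distinct atoms of both signs, and $u=u_L\in E_\Omega$ is a sequence, $L\to\infty$, with the following properties.
\begin{enumerate}
\item[(A1)] $\|u\|\leq C$, and $(u,v)=\int fv$ for all $v\in E_\Omega$, where $f=W|u|^{p-1}u$. Here $W-1\in C_c^\infty(D)$, $|W|\leq C$, and $W\geq1/2$ in a fixed neighbourhood of the atoms.
\item[(A2)] The measures $\omega^\pm$ converge, together with their total masses, to the sum of unit masses at the points $(x_i,\pi/4)$ with $\sigma_i=\pm1$.
\end{enumerate}
Let $\varrho^\pm$ be the distance in $\HH$ from the atoms of sign $\pm$, and let $\varrho=\min\{\varrho^+,\varrho^-\}$.

\begin{lemma}\label{decay}
For each $t>0$ we have $|u^\pm|_{L^q(\varrho^\pm\geq t)}\leq e^{-(t-o(1))\Lambda}$.
\end{lemma}

\begin{proof}
We treat $u^+$. Let $w=C\,\Gamma(|u^+|^{p-1}u^+)\succeq0$, with $C\geq\sup|W|$. Then $v=(u-w)^+$ belongs to $E_\Omega$, and $\|v\|^2\leq(u-w,v)\leq0$. Hence $0\preceq u^+\preceq w$.

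By (A2) there is $t_0\to0$ such that $|u^+|_{L^q(\varrho^+\geq t_0)}\to0$. Put $t_j=t_0+j\eta$, $A_j=|u^+|_{L^q(\varrho^+\geq t_j)}$ and $A_{-1}=|u^+|_q$. We split the source of $w$ along the levels $\varrho^+=t_0,\dots,t_j$. For the outermost part we use that $\Gamma:L^{q'}\to L^q$ has norm at most $1$. For the other parts we use Lemma \ref{kernel}(1) and Young's inequality. This gives
\begin{equation}\label{rec}
A_{j+1}\leq CA_j^p+\Lambda^C\sum_{i=0}^je^{-(j+1-i)(\Lambda-n)\eta}A_{i-1}^p .
\end{equation}
Let $\gamma=\Lambda^{1/2}-\Lambda^{1/4}$, $b_{-1}=b_0=0$ and $b_{j+1}=\min\{pb_j+1,\,b_j+\gamma\}$ for $j\geq0$. Fix $\kappa\in(0,1)$ with $Ce\kappa^{p-1}\leq1/2$. We claim that $A_j\leq\kappa e^{-b_j}$ for all $j\geq0$, if $L$ is large.

This is true for $j=0$. If it is true up to $j$, the first term in \eqref{rec} is at most $\frac\kappa2e^{-b_{j+1}}$. Since $b_{j+1}\leq pb_{i-1}+1+(j+1-i)\gamma$, the second is at most
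\[
C\Lambda^Ce^{-b_{j+1}}\sum_{l\geq1}e^{-l(\Lambda^{1/4}-1)}\leq\frac\kappa2e^{-b_{j+1}} .
\]
The claim follows. After $O(\log\Lambda)$ steps we have $b_j\geq\gamma/(p-1)$, and from then on $b_{j+1}=b_j+\gamma$. Thus $b_j\geq(j-C\log\Lambda)\gamma$, and we take $j=\lfloor(t-t_0)/\eta\rfloor$.
\end{proof}

The next result says that a descending motion lowers the energy.

\begin{proposition}\label{force}
Let $(X_i)$ be a descending motion of range $\ell$, and let $(X_i^L)\to(X_i)$ be motions with the same clusters. There are smooth vector fields $V=V_L$, compactly supported in $D$ and equal to $X_i^L$ on $B(x_i,\ell/3)$, such that for large $L$
\[
T:=-\int f\Big(V\cdot\nabla u+\frac1q\,u\dive V\Big)<0 .
\]
\end{proposition}

\begin{proof}
Fix a small $r>0$. The open $\ell/2$-neighbourhoods of the clusters are disjoint and contained in $D$. Using fixed cutoffs, let $V=X_i^L$ on $B(x_i,\ell/2-2r)$ and $V=0$ on $\{\varrho\geq\ell/2-r\}$. Let $\dot d(a,a')$ be the derivative of the distance when both points move along $V$. Note that $|\dot d|\leq C\min\{d,1\}$.

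Call a quantity {\em negligible} if it is $O(e^{-(\ell+c)\Lambda})$ for some $c>0$. The term with $\dive V$ is negligible by Lemma \ref{decay}, because $q(\ell/2-2r)>\ell$ for small $r$. Since $u=P\Gamma f=\Gamma f-\Gamma\mu[f]$, the rest of $T$ is $T_1+T_2$, where
\[
T_1=\frac12\iint\K'\,\dot d\,f\otimes f,\qquad T_2=-\Big\langle\mu[f],\int\K'\,\dot d\,f\Big\rangle .
\]
For $T_2$ the kernel is smooth on the relevant supports. For $T_1$, replace $\cosh d$ by $\cosh d+\eps$ in the kernel, symmetrize, and let $\eps\to0$. On one side we integrate by parts, using $f\in C^1(\Omega)$ from \eqref{reg}. On the other we use dominated convergence, since before projection $|\dot d\,\K'|$ is at most $C$ times the Riesz kernel. By the Hardy--Littlewood--Sobolev inequality, this also shows that the bilinear form in $T_1$ has norm at most $\Lambda^C$ on $L^{q'}$.

Put $f^\pm=W|u^\pm|^{p-1}u^\pm$ and $f_i=\one_{B(x_i,r)}f^{\sigma_i}\succeq0$. Then $f_i$ is charged at $x_i$. Indeed $|u|_{L^{q_1}(B(x_i,r))}\leq C\Lambda$ by \eqref{sub}, so the part of $B(x_i,r)$ where $|\sin L\phi|\leq e^{-\eps\Lambda}$ has $|u|^q$-mass $o(1)$. By (A2), $\int_{A_\eps(x_i)}|u^{\sigma_i}|^q\geq1/2$ for large $L$. Interpolating between $p$ and $q_1$, we get $\int_{A_\eps(x_i)}|u^{\sigma_i}|^p\geq\Lambda^{-C}$.

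\vskip2pt\noindent
{\em The term $T_1$.} Split $f$ into $f^\pm$, and split $\HH$ into cells of small fixed diameter. Consider the parts of signs $\sigma,\sigma'$ in cells containing $a,a'$. By Lemmas \ref{decay} and \ref{kernel}(1), and by the bound $\Lambda^C$ when the cells are close, they contribute at most $e^{-(\Psi_1-\eps)\Lambda}$, where
\[
\Psi_1=p\varrho^\sigma(a)+d(a,a')+p\varrho^{\sigma'}(a')
\]
and $\eps$ tends to zero with the diameter of the cells. One of the two cells must meet $\supp V$, and the cells outside a large ball are negligible all together.

Let $x_i,x_j$ be atoms nearest to $a,a'$. If they lie in different clusters, then
\[
\Psi_1\geq d(x_i,x_j)+(p-1)\big(\varrho^\sigma(a)+\varrho^{\sigma'}(a')\big).
\]
If they lie in the same cluster, then $\dot d(a,a')=0$ unless one of the points, say $a'$, has $\varrho(a')\geq\ell/2-2r$. In that case $\Psi_1\geq(p+1)\varrho(a')>\ell$. So on the support of $\dot d$ we have $\Psi_1\geq\ell$. Equality holds only at pairs of atoms as in \eqref{D1}, taken with their own signs. Up to negligible terms, $T_1$ is therefore the sum over these pairs of
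\[
\sigma_i\sigma_j\iint\K'\,\dot d\,f_i\otimes f_j .
\]
For small $r$, \eqref{D1} gives $\sigma_i\sigma_j\dot d\leq-c$ in this integral. We apply Lemma \ref{kernel}(2); the term with $\K(d+1)$ is negligible. So, up to negligible terms, each pair contributes at most
\begin{equation}\label{T1}
-c\,\langle f_i,\Gamma f_j\rangle\leq-e^{-(\ell+o(1))\Lambda},
\end{equation}
by Lemma \ref{kernel}(3).

\vskip2pt\noindent
{\em The term $T_2$.} Split both copies of $f$ as before, and also according to the sign of $W$. Split $\mu$ by a fine smooth partition of unity. Only the cells which meet $\HH\setminus D$ matter for $\mu$, and these are at distance at least $r/2$ from $\supp V$. By \eqref{bal} and Lemmas \ref{kernel}(1) and \ref{decay}, the cells at $a$, at $b\in\HH\setminus D$ and at $a'\in\supp V$ contribute at most $e^{-(\Psi_2-\eps)\Lambda}$, where
\[
\Psi_2=p\varrho^\sigma(a)+d(a,b)+d(b,a')+p\varrho^{\sigma'}(a')\geq2\varrho(b)\geq\ell .
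\]
Distant cells are again negligible all together. Equality $\Psi_2=\ell$ requires $a=x_i$ and $a'=x_j$, with their own signs, and $d(x_i,b)=d(x_j,b)=\ell/2$. Then both atoms lie on the inner normal to $\partial D$ at $b$, at the same depth, so $i=j$.

Up to negligible terms, $T_2$ is therefore the sum, over the atoms with $2\delta(x_i)=\ell$, of
\[
-\Big\langle\psi_i\,\mu[f_i],\int\K'\,\dot d\,f_i\Big\rangle .
\]
Here $\psi_i$ is a cutoff equal to $1$ near the set of boundary points nearest to $x_i$, and supported within $r/2$ of this set. For small $r$, \eqref{D2} gives $\dot d\geq c$ in this expression. We use $\mu[f_i]\succeq0$ and Lemma \ref{kernel}(2). The term with $\K(d+1)$ is negligible, and so is the error in removing $\psi_i$ afterwards, by the same estimate as above. So, up to negligible terms, the atom $x_i$ contributes at most
\[
-c\,\langle\mu[f_i],\Gamma f_i\rangle=-c\,\|\mu[f_i]\|_*^2 .
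\]
Let $B$ be a small ball outside $\overline D$ whose centre is within $\ell/2+\eps$ of $x_i$, and let $g=\one_B\sin L\phi$. Then $g$ is charged at the centre of $B$, and Lemma \ref{kernel}(3) gives
\[
|g|_{q'}\|\mu[f_i]\|_*\geq\langle g,\Gamma\mu[f_i]\rangle=\langle g,\Gamma f_i\rangle\geq e^{-(\ell/2+2\eps)\Lambda}.
\]
As $\eps$ is arbitrary, this contribution is also at most $-e^{-(\ell+o(1))\Lambda}$.

By the definition of the range there is at least one contribution of this kind or of the kind \eqref{T1}. It dominates all the negligible terms, so $T<0$.
\end{proof}

\section{Existence}\label{existence}

Assume that $\Omega$ is not conformally star-shaped, and fix the data of Proposition \ref{trap}. Choose $\rho>0$ such that, for every $x\in\Theta(Q)$, the balls $B(x_i,4\rho)$ are disjoint and contained in $D$. Let $\chi_i=\chi(d(x_i,\cdot))$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,\rho/2]$ and to $0$ on $[\rho,\infty)$. For $u\in E_\Omega$ and $x=\Theta(t)$ put
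\[
m_i=\int\chi_i|u|^q,\qquad\Phi_i=\int\chi_i\exp_{x_i}^{-1}(\cdot)\,|u|^q,\qquad m_0=|u|_q^q-\sum_i\int_{B(x_i,\rho/4)}|u^{\sigma_i}|^q .
\]
We work in the closed set
\[
\mathcal S=\Big\{(u,t)\in E_\Omega\times Q:\ \Phi_i=0\text{ and }|m_i-1|\leq\tau\text{ for }1\leq i\leq k,\ \ m_0\leq\tau,\ \ I(u)\leq\frac{ks}N+\tau^2\Big\},
\]
on which $\|u\|\leq C$. The function $\mathsf e(m)=m^{2/q}/2-m/q$ attains its maximum $s/N$ at $m=1$. Throughout, $L$ is large.

\begin{lemma}\label{shape}
If $(u,t)\in\mathcal S$, there are points $a_i\in\widehat\HH$ lying over $B(x_i,C\tau^2)$ such that
\[
|u|_q^q-\sum_i\omega^{\sigma_i}\big(\widehat B(a_i,\eta)\big)\leq C\tau^2 .
\]
In particular $m_0\leq C\tau^2<\tau$. Moreover, the map
\[
b=(m_1,\dots,m_k,t):\mathcal S\to\mathcal B:=[1-\tau,1+\tau]^k\times Q
\]
has a continuous right inverse.
\end{lemma}

\begin{proof}
Let $M_i=\omega^{\sigma_i}(B(x_i,\rho))$, so that $|M_i-1|\leq2\tau$, and let $M_0=|u|_q^q-\sum M_i$. Let $M_i'\leq M_i$ be the larger of $\tau$ and the supremum of $\omega^{\sigma_i}(\widehat B(a,\eta))$ for $a$ over $B(x_i,\rho/2)$. For any other centre or sign, a ball of radius $\eta$ has mass at most $m_0\leq\tau$. So \eqref{cc} gives
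\[
I(u)+C\tau^4\geq\sum_i\mathsf e(M_i)+\frac12\sum_iM_i\Big((M_i')^{\frac2q-1}-M_i^{\frac2q-1}\Big)+M_0\Big(\frac12\tau^{\frac2q-1}-\frac1q\Big).
\]
Since $\mathsf e(M_i)\geq s/N-C\tau^2$, we get $M_0+\sum(M_i-M_i')\leq C\tau^2$. This gives the points $a_i$. Their location follows from $\Phi_i=0$ and $\eta\leq\tau^2$.

Take $w$ from Lemma \ref{conc}. The measure $|w|^q$ has a barycentre $x_*\in\HH$, that is, $\int\exp_{x_*}^{-1}(\cdot)|w|^q=0$. Let $w_x$ be the image of $w$ under the translation and dilation of the half-space which sends $x_*$ to $x$. For $(m,t)\in\mathcal B$ put $u=\sum\sigma_im_i^{1/q}w_{x_i}$. By \eqref{ims}, $I(u)\leq\sum\mathsf e(m_i)+C\tau^4$. So $(u,t)\in\mathcal S$ and $b(u,t)=(m,t)$.
\end{proof}

The Hessian of $d^2/2$ in $\HH$ is at least the identity, and $m_0$ is small. Hence $\partial_{x_i}\Phi_i$ is uniformly invertible near $\mathcal S$, and the equations $\Phi_i=0$ determine $t$ locally as a $C^1$ function of $u\in L^q$. We use $u$ as a local coordinate on the manifold defined by these equations. Then $x_i$, $m_i$ and $b$ are $C^1$ functions of $u$, and
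\begin{equation}\label{mult}
\sum_i(\beta_i\,dm_i+\lambda_i\cdot dx_i)(v)=\sum_i\int\chi_i\big(q\beta_i+\lambda_i'\cdot\exp_{x_i}^{-1}(\cdot)\big)|u|^{p-1}u\,v .
\end{equation}
The linear map $(\beta,\lambda)\mapsto(\beta,\lambda')$ and its inverse are bounded. The factors in brackets vanish only on null sets unless their coefficients vanish. So $db$ is onto.

The set $\mathcal B$ is a product of balls. The intervals $[1-\tau,1+\tau]$ and the factors $B^{\rm out}$ are called {\em exit balls}. The ball $Q_0$ and the factors $B^{\rm in}$ are called {\em entrance balls}. For $(u,t)\in\mathcal S$ let $\mathcal C(u,t)\subset E_\Omega^*$ be the cone of all functionals $\sum c_l\,\nu_l\cdot db$. The sum runs over the balls on whose boundary the corresponding component of $b$ lies, $\nu_l$ is the outer normal, $c_l\geq0$ for exit balls, and $c_l\leq0$ for entrance balls.

\begin{lemma}\label{waz}
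There is $(u,t)\in\mathcal S$ with $I'(u)\in\mathcal C(u,t)$.
\end{lemma}

\begin{proof}
Suppose first that $\dist(I'(u),\mathcal C(u,t))\geq2\eps>0$ on $\mathcal S$. By separation, at each point there is a unit vector $v$ with $I'(u)v\leq-2\eps$ on which all the elements of $\mathcal C(u,t)$ are nonnegative. Since $db$ is onto, we can perturb $v$ so that $db(v)$ points strictly outward at the active exit boundaries and strictly inward at the active entrance boundaries. A partition of unity gives a locally Lipschitz field near $\mathcal S$ with these strict properties, with $\|v\|\leq2$, and with $I'(u)v\leq-\eps$.

Since $m_0<\tau$ on $\mathcal S$, a trajectory starting in $\mathcal S$ stays there until it reaches the boundary of an exit ball. This happens in finite time, because $I$ is bounded below on $\mathcal S$. By transversality the exit time is continuous. Compose the right inverse of Lemma \ref{shape}, the exit map, and $b$. The result is a retraction of $\mathcal B=\mathcal B^{\rm in}\times\mathcal B^{\rm out}$ onto $\mathcal B^{\rm in}\times\partial\mathcal B^{\rm out}$, where $\mathcal B^{\rm out}$ is the product of the exit balls. This is impossible, because the target has the homotopy type of a sphere.

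So there are $(u_j,t_j)\in\mathcal S$ and $F_j\in\mathcal C(u_j,t_j)$ with $I'(u_j)-F_j\to0$. Here $L$ is fixed. Along a subsequence, $t_j\to t$, $u_j\rightharpoonup u$, and the active boundaries do not change. By \eqref{sub}, $u_j\to u$ in $L^q$ over compact sets. Hence the functionals $dm_i$ and $dx_i$ converge strongly to independent limits, and $F_j$ converges along a subsequence. Let $w_j=u_j-u$. The Brezis--Lieb lemma gives
\[
|w_j|_q^2\leq\|w_j\|^2=|w_j|_q^q+o(1),\qquad|w_j|_q^q\leq\tau+o(1).
\]
As $\tau<1$, we conclude that $w_j\to0$ in $E$. The limit $(u,t)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each large $L$ take $(u,t)$ from Lemma \ref{waz}, and write
\[
I'(u)=\sum_i(\beta_i\,dm_i+\lambda_i\cdot dx_i).
\]
By \eqref{mult}, $(u,v)=\int fv$ on $E_\Omega$, where $f=W|u|^{p-1}u$ and
\[
W=1+\sum_i\chi_i\big(q\beta_i+\lambda_i'\cdot\exp_{x_i}^{-1}(\cdot)\big).
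\]
We show that all the multipliers vanish for large $L$.

\vskip2pt\noindent
{\em Step 1: $\beta=0$.} Take smooth $\zeta_0,\dots,\zeta_k$ with $\sum\zeta_i^2=1$ such that, for $i\geq1$, $\zeta_i=1$ on $B(x_i,\rho)$ and $\supp\zeta_i\subset B(x_i,2\rho)$. Then $\|\zeta_iu\|^2\geq m_i^{2/q}$. By \eqref{ims} and Lemma \ref{shape},
\[
\sum_{i\geq1}\|\zeta_iu\|^2\leq2I(u)+\frac2q\sum_{i\geq1}m_i+C\tau^2\leq\sum_{i\geq1}m_i^{2/q}+C\tau^2 .
\]
Hence
\begin{equation}\label{piece}
\|\zeta_iu\|^2=m_i^{2/q}+O(\tau^2).
\end{equation}
The variation $v=\zeta_i^2u$ changes neither the centres nor the other masses, and $dm_i(v)=qm_i$. So by \eqref{ims},
\[
q\beta_im_i=I'(u)v=m_i^{2/q}-m_i+O(\tau^2).
\]
If $m_i=1+\tau$ this gives $\beta_i<0$, and if $m_i=1-\tau$ it gives $\beta_i>0$. Both contradict $I'(u)\in\mathcal C(u,t)$. So $|m_i-1|<\tau$, and $\beta_i=0$.

\vskip2pt\noindent
{\em Step 2: a formula for $\lambda$.} Let $V$ be either an element of $\kk$, or a smooth field compactly supported in $D$ which is Killing on each $B(x_i,2\rho)$. Let $\varphi_\kappa$ be its flow, and put
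\[
u_\kappa=(\det D\varphi_{-\kappa})^{1/q}\,u\circ\varphi_{-\kappa}\in E_\Omega .
\]
Then $x_i(u_\kappa)=\varphi_\kappa(x_i)$ for small $\kappa$. By \eqref{reg} we may differentiate at $\kappa=0$, in $L^1(\R^N)$ and locally uniformly in $\Omega$. We have $\dot u=-V\cdot\nabla u-q^{-1}u\dive V$, so $|u|^{p-1}u\dot u$ is a divergence and has integral zero. Therefore
\begin{equation}\label{lambda}
\sum_i\lambda_i\cdot V(x_i)=\int(W-1)|u|^{p-1}u\,\dot u=\int f\dot u=\frac d{d\kappa}(u,u_\kappa)\Big|_{\kappa=0}.
\end{equation}
If $V\in\kk$, then $(u,u_\kappa)\leq\|u\|^2$ with equality at $\kappa=0$, so \eqref{lambda} vanishes. By Proposition \ref{trap}(1), $\lambda$ annihilates the directions of $Q_0$.

If $V$ has compact support, a change of variables gives $\|u_\kappa\|\leq(1+C|\kappa|)\|u\|$, where $C$ depends only on the support and the $C^2$ norm of $V$. So \eqref{lambda} gives $|\lambda|\leq C$. It follows that $|W|\leq C$, and that $W\geq1/2$ on a ball of fixed radius about each $x_i$.

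\vskip2pt\noindent
{\em Step 3: $\lambda=0$.} Suppose that $\lambda\neq0$ for infinitely many $L$. By Step 2 and the definition of $\mathcal C$, along a subsequence there is a fixed $j\geq1$ with $t_j\in\partial Q_j$. We may assume that $t$ converges. Then $u$ satisfies (A1) for the limiting atoms.

Cut $\zeta_iu$ off outside the ball $\widehat B(a_i,\eta)$ of Lemma \ref{shape}. By \eqref{piece} and \eqref{ims}, Lemma \ref{clifford} applies to the resulting functions. So the $\alpha$-coordinate of $a_i$ tends to $\pi/4$, and (A2) holds.

Let $(X_i^L)$ be the motion with velocity $d\Theta(v_j)$ at $t$. By Proposition \ref{trap}(2) it converges to a descending motion, whose range is at least $8\rho$. Proposition \ref{force} and \eqref{lambda} give
\[
\lambda\cdot d\Theta(v_j)<0\qquad\text{for large $L$}.
\]
But $v_j$ points inward at the entrance boundary and outward at the exit boundary. So $I'(u)\in\mathcal C(u,t)$ gives $\lambda\cdot d\Theta(v_j)\geq0$, a contradiction.

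Thus $I'(u)=0$ for every large $L$, and $U_L=S_L^{1/(q-2)}u$ is a sign-changing solution of \eqref{prob}, with
\[
[U_L]_s^2=|U_L|_q^q=(k+o(1))S_L^{N/2s}.
\]
Finally, interpolation between \eqref{hardy} and \eqref{sub} gives $1/2\leq m_1\leq CS_L^{q/2}\Lambda^{-c}$. Hence $S_L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
By Theorem \ref{main}, only the classical implication (1)$\Rightarrow$(3) remains. A solution belongs to $C^2(\overline\Omega)$. If $X$ satisfies \eqref{star}, multiply the equation by $X\cdot\nabla u+q^{-1}u\dive X$ and integrate over $\Omega$. This gives
\[
\int_{\partial\Omega}(\partial_\nu u)^2\,X\cdot\nu=0 .
\]
So $u$ has zero Cauchy data on an open part of $\partial\Omega$, and $u=0$ by unique continuation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $X$ satisfies \eqref{star}. By Theorem \ref{main} it is enough to reach a contradiction in each case.

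(1) For $t>0$ the flow $\varphi_t$ of $-X$ maps $\Omega$ into itself. The volume of $\varphi_t(\Omega)$ is nonincreasing, with negative derivative at $t=0$. So this group of M\"obius maps is not relatively compact. Hence there are points $\xi_\pm\in\R^N\cup\{\infty\}$, possibly equal, such that $\varphi_{\pm t}\to\xi_\pm$ locally uniformly away from $\xi_\mp$ as $t\to\infty$. If $\xi_-$ belonged to $\Omega$, then $\varphi_t(\Omega)$ would eventually contain any given point other than $\xi_+$, which is absurd. So $\xi_+\in\overline\Omega$, and the flow moves each compact subset of $\Omega$, within $\Omega$, into the intersection of $\Omega$ with a small ball about $\xi_+$. This intersection is contractible. So all homotopy groups of $\Omega$ vanish, and $\Omega$ is contractible.

(2) For a unit vector $e$, the radial component of $X$ at $Re$ is $cR+(a+R^2b)\cdot e$. For $|e_N|<\eps$ it is nonnegative when $R=R_2$ and nonpositive when $R=R_1$. Using both $e$ and $-e$, we get $c=0$, and then $a+R_1^2b=a+R_2^2b=0$. So $X(\xi)=A\xi$ is divergence free and $\int_{\partial\Omega}X\cdot\nu=0$, contrary to \eqref{star}.
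\end{proof}

\begin{thebibliography}{99}

\bibitem{AMPW} W. Ao, M. Musso, F. Pacard, J. Wei, Solutions without any symmetry for semilinear elliptic problems, {\em J. Funct. Anal.} {\bf 270} (2016), 884--956.

\bibitem{BC} A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, {\em Comm. Pure Appl. Math.} {\bf 41} (1988), 253--294.

\bibitem{Bre} H. Brezis, Elliptic equations with limiting Sobolev exponents: the impact of topology, {\em Comm. Pure Appl. Math.} {\bf 39} (1986), S17--S39.

\bibitem{CCL} A. Carpio Rodr\'iguez, M. Comte, R. Lewandowski, A nonexistence result for a nonlinear equation involving critical Sobolev exponent, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 9} (1992), 243--261.

\bibitem{Cla} M. Clapp, Entire nodal solutions to the pure critical exponent problem arising from concentration, {\em J. Differential Equations} {\bf 261} (2016), 3042--3060.

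\bibitem{CF} M. Clapp, J. Faya, Multiple solutions to the Bahri--Coron problem in some domains with nontrivial topology, arXiv:1212.5130.

\bibitem{CW} M. Clapp, T. Weth, Minimal nodal solutions of the pure critical exponent problem on a symmetric domain, {\em Calc. Var. Partial Differential Equations} {\bf 21} (2004), 1--14.

\bibitem{Cor} J.-M. Coron, Topologie et cas limite des injections de Sobolev, {\em C. R. Acad. Sci. Paris S\'er. I} {\bf 299} (1984), 209--212.

\bibitem{Dan} E.N. Dancer, A note on an equation with critical exponent, {\em Bull. London Math. Soc.} {\bf 20} (1988), 600--602.

\bibitem{Dan2} E.N. Dancer, Remarks on the pure critical exponent problem, {\em Bull. Austral. Math. Soc.} (1998).

\bibitem{Ding} W.Y. Ding, Positive solutions of $\Delta u+u^{(n+2)/(n-2)}=0$ on contractible domains, {\em J. Partial Differential Equations} {\bf 2} (1989), 83--88.

\bibitem{FW} M.M. Fall, T. Weth, Nonexistence results for a class of fractional elliptic boundary value problems, {\em J. Funct. Anal.} {\bf 263} (2012), 2205--2227.

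\bibitem{HS} V. Hern\'andez-Santamar\'ia, A. Salda\~na, Existence and convergence of solutions to fractional pure critical exponent problems, arXiv:2102.08546.

\bibitem{IMS} A. Iannizzotto, S. Mosconi, M. Squassina, $H^s$ versus $C^0$-weighted minimizers, {\em NoDEA Nonlinear Differential Equations Appl.} {\bf 22} (2015), 477--497.

\bibitem{Izm} I. Izmestiev, Projective background of the infinitesimal rigidity of frameworks, {\em Geom. Dedicata} {\bf 140} (2009), 183--203.

\bibitem{Kap} N. Kapouleas, Compact constant mean curvature surfaces in Euclidean three-space, {\em J. Differential Geom.} {\bf 33} (1991), 683--715.

\bibitem{MSS} S. Mosconi, N. Shioji, M. Squassina, Nonlocal problems at critical growth in contractible domains, arXiv:1504.00551.

\bibitem{DLMF} F.W.J. Olver et al. (eds.), {\em NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{Pas} D. Passaseo, Multiplicity of positive solutions of nonlinear elliptic equations with critical Sobolev exponent in some contractible domains, {\em Manuscripta Math.} {\bf 65} (1989), 147--165.

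\bibitem{Poh} S.I. Pohozaev, On the eigenfunctions of the equation $\Delta u+\lambda f(u)=0$, {\em Dokl. Akad. Nauk SSSR} {\bf 165} (1965), 36--39.

\bibitem{Rei} W. Reichel, {\em Uniqueness Theorems for Variational Problems by the Method of Transformation Groups}, Lecture Notes in Math. 1841, Springer, 2004.

\bibitem{RS} X. Ros-Oton, J. Serra, The Pohozaev identity for the fractional Laplacian, {\em Arch. Ration. Mech. Anal.} {\bf 213} (2014), 587--628.

\bibitem{SSS} S. Secchi, N. Shioji, M. Squassina, Coron problem for fractional equations, arXiv:1401.5967.

\bibitem{Ser} \'E. S\'er\'e, Existence of infinitely many homoclinic orbits in Hamiltonian systems, {\em Math. Z.} {\bf 209} (1992), 27--42.

\end{thebibliography}

\end{document}
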